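\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\renewcommand\P{\mathbf{P}}
\newcommand\E{\mathbf{E}}
\newcommand\R{\mathbf{R}}
\newcommand\Z{\mathbf{Z}}
\newcommand\C{\mathbf{C}}
\newcommand\ii{\mathrm{i}}
\newcommand\eps{\varepsilon}
\newcommand\gap{\operatorname{gap}}
\newcommand\rk{\operatorname{rank}}
\newcommand\dist{\operatorname{dist}}
\newcommand\supp{\operatorname{supp}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\tor[1]{\|#1\|_{\R/\Z}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Pseudospectral shattering without a density]{Random matrices: Pseudospectral shattering without a density}
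\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complex matrix of order $n$ and norm at most $n^\gamma$, and let $N_n$ be a random matrix whose entries are iid copies of a random variable $\xi$. If $\xi$ is Gaussian, then with high probability $M+N_n$ has polynomially separated eigenvalues and a polynomially conditioned basis of eigenvectors. This is called \emph{pseudospectral shattering}. The known proofs need a bounded density.

We prove shattering for every non-constant $\xi$ of finite variance, and in particular for random signs. The noise may also be sparse.

The main ingredient is a least singular value bound for $M+N_n$ whose dependence on the threshold is linear, as it is for Gaussian noise. It comes from an inverse Littlewood--Offord theorem that takes the rank of the additive structure into account. The same argument determines, up to a constant factor, the optimal exponent in the smoothed analysis of the least singular value with discrete noise.
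\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Let $G$ be a complex matrix of order $n$ with eigenvalues $\lambda_1,\dots,\lambda_n$. Its \emph{minimum gap} and \emph{eigenvector condition number} are
$$\gap(G):=\min_{i\ne j}|\lambda_i-\lambda_j|,\qquad \kappa_V(G):=\inf\{\|V\|\,\|V^{-1}\| : V^{-1}GV\text{ is diagonal}\},$$
with $\kappa_V=\infty$ if $G$ is not diagonalizable. If $\gap(G)\ge\eps$ and $\kappa_V(G)\le1/\eps$, then by the Bauer--Fike theorem the $\eps^2/3$-pseudospectrum of $G$ lies in $n$ disjoint disks, one around each eigenvalue.

Let $N_n$ be the matrix of order $n$ whose entries are iid copies of a complex random variable $\xi$. We say that $\xi$ \emph{shatters} a class of matrices if for all $A,\gamma>0$ there is $B$ such that
\begin{equation}\label{shatter}
\P\big(\gap(M+N_n)\ge n^{-B}\ \text{ and }\ \kappa_V(M+N_n)\le n^{B}\big)\ge1-n^{-A}
\end{equation}
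for all large $n$ and all $M$ in the class with $\|M\|\le n^\gamma$. After rescaling, this says that noise of any inverse polynomial size makes the eigenproblem well conditioned. The subject of this paper is the following question.

\vskip2mm
{\it Shattering problem.} Does \eqref{shatter} hold for arbitrary $M$ when $\xi$ has no density, for instance when $\xi$ is a random sign?
\vskip2mm

The study of such statements goes back to Davies \cite{Dav}, who conjectured that every matrix is close to one with a well conditioned eigenbasis. Banks, Kulkarni, Mukherjee and Srivastava \cite{BKMS} proved this by adding complex Gaussian noise. Banks, Garza-Vargas, Kulkarni and Srivastava \cite{BGKS1} added control of the gap, coined the term shattering, and used it to diagonalize a general matrix in nearly matrix multiplication time. Real noise is harder. It was treated by the same authors \cite{BGKS2} and by Jain, Sah and Sawhney \cite{JSS1}.

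\begin{theorem}[\cite{BGKS1,BGKS2,JSS1}]
A complex Gaussian variable shatters the complex matrices, and a real Gaussian variable shatters the real matrices.
\end{theorem}

The results of \cite{BGKS2} extend to real laws with a bounded density. Sharper estimates under a density hypothesis are due to Erd\H{o}s and Ji \cite{EJ}, and sparse Gaussian noise was handled by Shah, Srivastava and Zeng \cite{SSZ}. One can round a Gaussian to a precision finer than the desired gap, but the resulting law has polynomially many atoms, and this says nothing about a fixed discrete law.

For discrete laws, Ge \cite{Ge} and Luh and O'Rourke \cite{LO} bounded the gap of an iid matrix, without an arbitrary shift. Nguyen, Tao and Vu \cite{NTV} allowed a polynomially large shift in the Hermitian case, where eigenvalues interlace and $\kappa_V=1$. For general $M$ and random sign noise, we know of no earlier proof even that $M+N_n$ is diagonalizable with high probability. Our main result removes the density hypothesis altogether.

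\begin{theorem}[Shattering]\label{main}
Every non-constant complex random variable of finite variance shatters the complex matrices.
\end{theorem}

We shall prove more than this:
\begin{itemize}
\item the noise may be sparse, with about $n^{1+\alpha}$ non-zero entries for any $\alpha>0$;
\item the entries need not be identically distributed;
\item for polynomially bounded noise, the probability of a multiple eigenvalue is at most $\exp(-n^c)$.
\end{itemize}
The following definition covers these extensions.

\begin{definition}[Noise]\label{noise}
Let $0<\alpha<1$, $\gamma\ge1$ and $\mu:=n^{-1+\alpha}$. Let $\sigma$ be a fixed probability measure with compact support in $\C\setminus\{0\}$. A random matrix with $n$ columns is an \emph{$(\alpha,\gamma)$-noise} with \emph{step law} $\sigma$ if its entries have the form
$$\xi_{ij}=a_{ij}+d_{ij}\eta_{ij},$$
where the pairs $(a_{ij},d_{ij})$ and the variables $\eta_{ij}$ are jointly independent, $|a_{ij}|\le n^\gamma$, each $d_{ij}$ has law $(1-\mu)\delta_0+\mu\sigma$, and each $\eta_{ij}$ is uniform on $\{0,1\}$. We require in addition that the noise is either \emph{real}, meaning that all $a_{ij},d_{ij}$ are real, or \emph{planar}, meaning that $\sigma$ is not supported on a line through the origin.
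\end{definition}

\begin{example}
Independent entries equal to $\pm1$ with probability $\mu/4$ each, and to $0$ otherwise, form a real noise. So do independent $0/1$ entries with arbitrary means in $[\mu,1-\mu]$; here $\sigma=\delta_1$. General iid entries are reduced to Definition \ref{noise} in Section \ref{sec-final}.
\end{example}

\begin{theorem}[Shattering by sparse noise]\label{main2}
Let $0<\alpha<1$ and $\gamma\ge1$. There are $c,C>0$ such that the following holds for all large $n$. If $M$ is a complex matrix of order $n$ with $\|M\|\le n^\gamma$, and $N$ is an $(\alpha,\gamma)$-noise of order $n$, then for every $\eps>0$
$$\P\big(\gap(M+N)<\eps\ \text{ or }\ \kappa_V(M+N)>1/\eps\big)\le n^C\eps^c+\exp(-n^c).$$
\end{theorem}

\begin{remark}
Positivity of $\alpha$ is needed. If $M=0$ and each entry is non-zero with probability $O(1/n)$, then many rows vanish and $0$ is a multiple eigenvalue.
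\end{remark}

Our starting point is the idea by which Tao and Vu \cite{TVcirc} removed the density hypothesis from the circular law. A vector with a large small ball probability is additively structured, and there are so few such vectors that a union bound shows none of them is annihilated by $M+N_n$. Approximating a vector by a net point costs a power of $\|M\|$, and in \cite{TVcirc} this cost is absorbed by pigeonholing over scales. The outcome is a bound $\P(s_n(M+N_n)\le\eps)\le n^{C}\eps^{c}$ with $c$ of order $1/\gamma$. That is enough for the circular law but not for shattering. We pay the cost in a different way, using the \emph{rank} of the additive structure, and recover the Gaussian exponents.

Section \ref{sec-lsv} states the resulting singular value bounds. Section \ref{sec-null} states the theorem on null vectors from which they follow. The inverse Littlewood--Offord theorem is proved in Sections \ref{sec-res} and \ref{sec-ilo}, and is applied to null vectors in Sections \ref{sec-rank} and \ref{sec-per}. The proofs are completed in Sections \ref{sec-proofs} and \ref{sec-final}.

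\begin{definition}[Notation]
Throughout, $n$ is sufficiently large in terms of $\alpha,\gamma,\sigma$, and of $A$ where it appears. Constants implied by $O(\cdot)$, $\ll$ and $\gg$ may depend on $\sigma$; any other dependence is shown by subscripts. The exponents called $c,C,C_0$ in Theorem \ref{main2} and Sections \ref{sec-lsv}--\ref{sec-null} do not depend on $\sigma$. We write $\ii=\sqrt{-1}$ and $e(t)=e^{2\pi\ii t}$. The distance from $t$ to $\Z$ is $\tor t$, and $B(R)$ is the closed disk of radius $R$ about $0$. For vectors, $|v|$ is the Euclidean norm, $|v|_\infty$ is the sup norm, and $x\cdot v=\sum x_jv_j$. Singular values are ordered $s_1\ge\dots\ge s_n$. Real and imaginary parts of matrices are taken entrywise.
\end{definition}

\section{Bounds for the two smallest singular values}\label{sec-lsv}

Near an ill conditioned eigenvalue of $G$, one of $s_n(G-z)$ and $s_{n-1}(G-z)$ is unusually small. This reduction underlies \cite{Ge,BGKS1,BGKS2,JSS1}. Since the eigenvalue is random, one has to take a union bound over a fine net of points $z$, and the exponent of $\eps$ in the singular value bounds must beat the size of the net. From now on put $c_0:=\alpha/500$.

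\begin{theorem}[Least singular value]\label{lsv}
There is $C_0=C_0(\alpha)$ such that, for $M$ and $N$ as in Theorem \ref{main2}, the following hold.
\begin{itemize}
\item[(i)] For every $\eps>0$, $\ \P(s_n(M+N)\le\eps)\le n^{C_0\gamma^2}\eps+\exp(-n^{c_0})$.
\item[(ii)] For every fixed $A\ge1$, $\ \P\big(s_n(M+N)\le n^{-A-C_0\gamma\sqrt A}\big)\le n^{-A}$.
\end{itemize}
\end{theorem}

For Gaussian noise, a bound linear in $\eps$ holds for all shifts \cite{SST}. For discrete noise it was known when $\|M\|=O(\sqrt n)$ \cite{RV}, and more generally when a positive proportion of the singular values of $M$ are $O(\sqrt n)$ \cite{JSS2}.

\begin{remark}[Sharpness]
Consider the least $B$ for which $\P(s_n(M+N)\le n^{-B})\le n^{-A}$ whenever $\|M\|\le n^\gamma$. Tao and Vu \cite{TVsmooth} proved $B=O(\gamma A)$. Jain, Sah and Sawhney \cite{JSS2} proved $B\gg\gamma\sqrt A$ for iid noise with values in $\{0,\pm1\}$. For such noise and $\gamma\ge2$ one also has $B\ge A-o(1)$. Indeed, for $M=\operatorname{diag}(n^2,\dots,n^2,t)$ with $t$ uniform in $[-3,3]$, the last Schur complement has modulus at most $\eps\le1$ with probability $\eps/3$. Part (ii) therefore shows that the order of magnitude of $B$ is $A+\gamma\sqrt A$. Taking $A$ to be a small multiple of $\gamma^2$ shows that the exponent $\gamma^2$ in (i) has the right order as well.
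\end{remark}

Real noise cannot give an exponent better than $1$ at a real shift. As in \cite{Ge,BGKS2,JSS1}, a second power of $\eps$ is gained from the imaginary part of the shift.

\begin{theorem}[Higher exponents]\label{lsv2}
There is $C=C(\alpha,\gamma)$ such that, for $M$ and $N$ as in Theorem \ref{main2} and every $\eps>0$, the following hold.
\begin{itemize}
\item[(i)] $\P(s_{n-1}(M+N)\le\eps)\le n^C\eps^2+\exp(-n^{c_0})$.
\item[(ii)] If at least $n/2$ singular values of $\Im M$ are at least $y$, where $\exp(-n^{c_0})\le y\le1$, then
\begin{align*}
\P(s_n(M+N)\le\eps)&\le(n/y)^C\eps^2+\exp(-n^{c_0}),\\
\P(s_{n-1}(M+N)\le\eps)&\le(n/y)^C\eps^4+\exp(-n^{c_0}).
\end{align*}
\end{itemize}
\end{theorem}

\section{Small ball probabilities of null vectors}\label{sec-null}

For $v\in\C^n$ and $\beta>0$, define the \emph{small ball probability}
$$p_\beta(v):=\sup_{X,z}\P(|X\cdot v-z|\le\beta),$$
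where $z\in\C$ and $X$ ranges over the $1\times n$ noises with the given $\alpha,\gamma,\sigma$.

In Sections \ref{sec-null}--\ref{sec-per}, $n'$ is $n-1$ or $n-2$. We fix a complex $n'\times n$ matrix $F$ with $\|F\|\le n^\gamma$, and $N$ is an $n'\times n$ noise. A \emph{null vector} is a unit vector $v$ with $(F+N)v=0$.

\begin{theorem}[Null vectors are unstructured]\label{null}
Put $\beta_0:=\exp(-n^{2c_0})$. There are $C_0=C_0(\alpha)$ and $C=C(\alpha,\gamma)$ such that each of the following holds, for all null vectors $v$, outside an event of probability at most $\exp(-n^{\alpha/2})$.
\begin{itemize}
\item[(i)] $p_\beta(v)\le n^{C_0\gamma^2}\beta$ for all $\beta\ge\beta_0$.
\item[(ii)] For fixed $A\ge1$ and $\beta=n^{-A-C_0\gamma\sqrt A}$, we have $p_\beta(v)\le n^{-A}$.
\item[(iii)] If at least $n/3$ singular values of $\Im F$ are at least $y$, where $\exp(-n^{c_0})\le y\le1$, then $p_\beta(v)\le(n/y)^C\beta^2$ for all $\beta\ge\beta_0$.
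\end{itemize}
\end{theorem}

The example of \cite{JSS2} is a useful guide; this paragraph and the next are only motivation. Let $F=(\Lambda I\,|\,0)$ with $\Lambda=n^\gamma$ an integer, and let $N=(N'\,|\,b)$ have bounded integer entries. The null vector is proportional to $v=(-(\Lambda+N')^{-1}b,1)$. For a new row $X=(X',x)$ we get
$$X\cdot v=x-\Lambda^{-1}X'b+\Lambda^{-2}X'N'b-\Lambda^{-3}X'N'^2b+\cdots.$$
The $j$th digit of this expansion is spread over about $n^{j/2}$ values. So $v$ really is structured, but only through its first $2\gamma$ digits or so. Each of those digits adds one generator to the progression that contains the coordinates of $v$.

We show that this behavior is general. Each generator saves a fixed power of $n$ in the count of structured vectors, whereas passing to a net loses only $n^{O(\gamma)}$. Hence a null vector has rank $O_\alpha(\gamma)$ at every scale, however fine. If such a vector has many resonant frequencies, then Dirichlet's principle produces frequencies that are almost exact periods. Almost exact periods can be excluded by a second union bound.

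\section{Resonant frequencies}\label{sec-res}

Fix the parameters
$$m:=\lfloor n^{\alpha/50}\rfloor,\quad L:=n^{\gamma+2},\quad n_0:=n/m^{20},\quad T:=\sqrt{m/\mu},\quad R_*:=\exp(\sqrt m),$$
and $t_0:=\lceil100/\alpha\rceil$, so that $m^{t_0}\ge n$. A \emph{scale} is a number $R=L^j\le R_*$ with $j\ge0$ an integer. The $\ell^1$ norms of a row of $F$ and of a row of $N$ add up to at most $L$. Thus
\begin{equation}\label{approx}
|(F+N)v'|_\infty\le L|v-v'|_\infty\qquad\text{for every null vector }v\text{ and every }v'\in\C^n.
\end{equation}

Let $\Omega:=\{1,\dots,n\}\times\supp\sigma$, with the product of counting measure and $\sigma$. For a Borel set $J\subset\Omega$, we write $|J^c|$ for the measure of its complement. By averaging, there is $d\in\supp\sigma$ such that $(j,d)\in J$ for all but at most $|J^c|$ indices $j$.

Let $v$ be a unit vector. For $\omega=(j,d)\in\Omega$ put $v_\omega:=dv_j$, and for $\theta\in\C$ put
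$$\|\theta\|_J:=\Big(\int_J\tor{\Re(\theta v_\omega)}^2\,d\omega\Big)^{1/2}.$$
This is a summed version of the $x$-norm of \cite{TVcirc}. It is even and subadditive, and $\|\theta\|_J\ll|\theta|$. For a scale $R$, define the sets of \emph{resonant frequencies}
\begin{align*}
\Sigma_J(R)&:=\{\theta\in\Z[\ii]:|\theta|\le mR,\ \|\theta\|_J\le T\},\\
\Sigma^+_J(R)&:=\{\theta\in\Z[\ii]:|\theta|\le2mR,\ \|\theta\|_J\le2T\},
\end{align*}
and their densities
$$P_J(R):=R^{-2}\#\Sigma_J(R),\qquad P_J^+(R):=R^{-2}\#\Sigma_J^+(R).$$
We write $P_J(v,R)$ when $v$ needs to be shown. Note that $R^{-2}\le P_J(R)\le P_J^+(R)\ll m^2$, and that $P_J(R)$ decreases as $J$ grows.

The next lemma is a conditional form of the Ess\'een--Hal\'asz inequality \cite{Hal}.

\begin{lemma}[Resonances control small balls]\label{ess}
Let $X=(a_j+d_j\eta_j)_{j\le n}$ be a row of noise. Let $\mathcal F_J$ be the $\sigma$-algebra generated by all pairs $(a_j,d_j)$ and by those $\eta_j$ for which $(j,d_j)\notin J$. For every scale $R$, every $z\in\C$ and every event $E\in\mathcal F_J$,
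$$\P\big(E\cap\{|X\cdot v-z|\le1/R\}\big)\ll\P(E)\,P_J(R)+e^{-m}.$$
In particular, $p_{1/R}(v)\ll P_J(R)$.
\end{lemma}

\begin{proof}
The indicator of $B(1/R)$ at $\zeta$ is at most
$$e^\pi e^{-\pi R^2|\zeta|^2}=e^\pi R^{-2}\int_\C e(\Re(\theta\zeta))\,e^{-\pi|\theta|^2/R^2}\,d\theta.$$
So the conditional probability of $|X\cdot v-z|\le1/R$, given $\mathcal F_J$, is at most
$$e^\pi R^{-2}\int_\C W(\theta)e^{-\pi|\theta|^2/R^2}\,d\theta,\qquad W(\theta):=\prod_{j:(j,d_j)\in J}|\cos(\pi\Re(\theta d_jv_j))|.$$
The points within distance $1$ of $\Sigma_J(R)$ contribute $O(P_J(R))$. For any other $\theta$, comparison with the nearest Gaussian integer shows that $|\theta|\ge mR/2$ or $\|\theta\|_J\ge T/2$. The first region contributes $O(e^{-\pi m^2/4})$. In the second, the inequality $|\cos\pi t|\le1-4\tor t^2$ gives $\E W(\theta)\le\exp(-4\mu\|\theta\|_J^2)\le e^{-m}$. Multiply by the indicator of $E$ and take expectations. The last claim follows because $e^{-m}\le R^{-2}$.
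\end{proof}

\section{Rank and an inverse Littlewood--Offord theorem}\label{sec-ilo}

Fix a unit vector $v$, a set $J$ and a scale $R$. We put the resonant frequencies inside a generalized arithmetic progression, by the standard device of dissociated sets \cite{TVbook}.

Choose a maximal subset of $\Sigma_J^+(R)$ whose subset sums are all distinct. If it has $m'$ elements, then $2^{m'}\ll(m'mR)^2$, so $m'\ll\sqrt m$. By maximality, every element of $\Sigma^+_J(R)$ is a combination of these elements with coefficients in $\{0,\pm1\}$. Adjoin $1$ and $\ii$, and pad with zeros, to obtain a tuple $\Theta=(\theta_1,\dots,\theta_m)$ with $\theta_1=1$ and $\theta_2=\ii$. Put
$$Q_t:=\Big\{\sum_{s\le m}c_s\theta_s:\ c_s\in\Z,\ |c_s|\le t\Big\},\qquad\text{so that}\quad\Sigma_J^+(R)\subset Q_1.$$
Define the \emph{core}
$$I:=\{\omega\in J:\ |v_\omega|\le m^{-12}\text{ and }\tor{\Re(\theta_sv_\omega)}\le m^{-12}\text{ for all }s\}.$$
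By Chebyshev's inequality, $J\setminus I$ has measure $O(m^{25}T^2)=O(n/m^{24})$. Hence
\begin{equation}\label{core}
|I^c|\le|J^c|+n_0.
\end{equation}

Let $k:=m^{10}$. For $\theta\in Q_k$ and $\omega\in I$, the number $\Re(\theta v_\omega)$ is within $1/m$ of an integer, which we call $\nu(\theta)(\omega)$. This defines functions $\nu(\theta):I\to\Z$. They satisfy $\nu(1)=\nu(\ii)=0$ and
\begin{equation}\label{additive}
\nu\Big(\sum c_s\theta_s\Big)=\sum c_s\nu(\theta_s)\qquad\text{for integers }|c_s|\le k.
\end{equation}

\begin{definition}[Rank]
Fix one choice of $\Theta$ for each triple $(v,J,R)$. The \emph{rank} $\rk_J(v,R)$ is the dimension of the real span of $\nu(\theta_1),\dots,\nu(\theta_m)$.
\end{definition}

\begin{lemma}[Rank forces growth]\label{growth}
If $r=\rk_J(v,R)$, then $\#Q_k\ge(k/3m)^{r+2}\#Q_1$.
\end{lemma}

\begin{proof}
Put $\Phi(\theta):=(\theta,\nu(\theta))$. Since $\nu(1)=\nu(\ii)=0$, the vectors $\Phi(\theta_s)$ span a real space of dimension $r+2$. Among them choose a basis $\Phi(\theta_{s_1}),\dots,\Phi(\theta_{s_{r+2}})$ of maximal volume. By Cramer's rule, each $\Phi(\theta_s)$ has coordinates in $[-1,1]$ in this basis. So $\Phi(Q_1)$ has coordinates in $[-m,m]$. The sets
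$$Q_1+3m\sum_{t\le r+2}c_t\theta_{s_t},\qquad c_t\in\Z,\quad|c_t|\le(k-1)/3m,$$
lie in $Q_k$. By \eqref{additive} their images under $\Phi$ are disjoint, so they are disjoint.
\end{proof}

The inverse theorem is an entropy bound of the kind used in \cite{TVcirc}. That the saving should grow with the rank is known from the sharp inverse theorems of Tao and Vu \cite{TVsharp} and Nguyen and Vu \cite{NV}, and the use of Parseval's identity below follows \cite{NV}. We need a version valid at exponentially fine scales, and give a direct proof.

\begin{theorem}[Inverse Littlewood--Offord theorem]\label{ilo}
Let $R$ be a scale, $p>0$, and $r\ge0$ an integer. Consider the unit vectors $v$ for which some $J$ satisfies
$$|J^c|\le2n_0,\qquad P_J^+(v,R)\ge p,\qquad\rk_J(v,R)=r.$$
They can be partitioned into at most $2^n(\chi_r/p)^n$ sets of $\ell^\infty$ diameter at most $1/R$, where $\chi_0:=m^7$ and $\chi_r:=m^{-2r}$ for $r\ge1$.
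\end{theorem}

\begin{proof}
We may assume that there is such a vector. Its tuple $\Theta$ consists of Gaussian integers in $B(2mR)$, so there are $e^{o(n)}$ possibilities for $\Theta$. Fix one that occurs. By Lemma \ref{growth},
$$\#Q_k\ge(k/3m)^{r+2}R^2p.$$
Consider the Bohr set
$$\mathcal B:=\{\zeta\in B(m^{-12}):\ \tor{\Re(\theta_s\zeta)}\le m^{-12}\text{ for all }s\},$$
which depends only on $\Theta$. Put $\varrho:=1/(200km^2R)$. If $\zeta$ is within $\varrho$ of $\mathcal B$, then $\tor{\Re(\theta\zeta)}\le1/50$ for all $\theta\in Q_k$. Therefore
$$\Big|\sum_{\theta\in Q_k}e(\Re(\theta\zeta))\Big|\ge\tfrac12\#Q_k.$$
By Parseval's identity on the unit square centered at $0$, the set of such $\zeta$ has area at most $4/\#Q_k$. A maximal $2\varrho$-separated subset of $\mathcal B$ therefore has size
$$O\big(\varrho^{-2}/\#Q_k\big)=O\big(m^6(3m^{-9})^r/p\big)\le\chi_r/p.$$
So $\mathcal B$ is covered by at most $\chi_r/p$ disks of radius $2\varrho=o(1/R)$. Since $0\in\mathcal B$, we also see that $\chi_r/p\ge1$.

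By \eqref{core}, there is $d\in\supp\sigma$ such that $dv_j\in\mathcal B$ for all but at most $3n_0$ indices $j$. Specify $d$ to within $\varrho$, the set of exceptional indices, and each exceptional coordinate to within $\varrho$. There are $e^{o(n)}$ ways to do so, because $n_0\log(1/\varrho)=o(n)$. For each other $j$, specify a disk containing $dv_j$. These data determine $v$ to within $O(\varrho)$ in $\ell^\infty$.
\end{proof}

Small rank has the complementary consequence that many resonances come close to being exact. Call $\theta\in\Z[\ii]$ an \emph{$(I,\eps)$-period} of $v$ if $\tor{\Re(\theta v_\omega)}\le\eps$ for all $\omega\in I$.

\begin{lemma}[Clustering]\label{cluster}
Let $r$ and $I$ be the rank and core of $(v,J,R)$, and let $0<\eps<1$. Then $\Sigma_J(R)$ can be partitioned into at most $(5/\eps)^{r+2}$ sets such that the difference of any two points in the same set is an $(I,\eps)$-period.
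\end{lemma}

\begin{proof}
For $\theta\in Q_1$, consider the function $\omega\mapsto\Re(\theta v_\omega)-\nu(\theta)(\omega)$ on $I$. These functions lie in the sup norm unit ball of a real vector space of dimension at most $r+2$. By the usual volume argument, that ball is a union of at most $(5/\eps)^{r+2}$ sets of diameter at most $\eps$.
\end{proof}

\section{Null vectors have bounded rank}\label{sec-rank}

All our union bounds follow the same pattern. We partition a deterministic set of unit vectors into parts of small diameter, choose a representative \emph{inside} each part, and apply \eqref{approx}. We begin with sparse vectors, using the pigeonhole argument from the sparse case of \cite{TVcirc}. Put $K:=2t_0+1$.

\begin{lemma}[Many large coordinates]\label{spread}
Outside an event of probability at most $\frac13\exp(-n^{\alpha/2})$, every null vector has more than $3n_0$ coordinates of modulus at least $L^{-K}$.
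\end{lemma}

\begin{proof}
Let $\tau_t:=L^{-2t-1}$, and let $q_t(v)$ be the number of coordinates of modulus at least $\tau_t$. For a unit vector, $q_0\ge1$. If $q_{t_0}\le3n_0$, then since $m^{t_0}\ge n$ there is $t<t_0$ with $q_{t+1}\le mq_t$.

Fix $t$ and $q\le3n_0$. The unit vectors with $q_t=q$ and $q_{t+1}\le mq$ can be partitioned into $\exp(O_{\alpha,\gamma}(mq\log n))\le\exp(m^2q)$ parts of $\ell^\infty$ diameter at most $2\tau_{t+1}$. If a part with representative $v'$ contains a null vector, then $|(F+N)v'|_\infty\le2\tau_t/L$.

In a given row $i$, with probability $1-(1-\mu)^q\ge\frac12\min(1,\mu q)$ there is $j$ with $d_{ij}\neq0$ and $|v'_j|\ge\tau_t$. In that case at most one of the two values of $\eta_{ij}$ is compatible with the required inequality. Hence all rows satisfy it with probability at most $\exp(-\frac18\min(n,n^\alpha q))$. As $m^2q=o(\min(n,n^\alpha q))$, summing over the parts and over $t,q$ proves the lemma.
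\end{proof}

\begin{lemma}[Decay in proportion to the rank]\label{decay}
Outside an event of probability at most $e^{-n}$, the following holds for every null vector $v$, every $J$ with $|J^c|\le2n_0$, and every scale $R\ge L$. If $r:=\rk_J(v,R)\ge1$, then
\begin{equation}\label{dec}
P_J^+(v,R)\le m^{-r}P_J(v,R/L).
\end{equation}
\end{lemma}

\begin{proof}
Fix $R$, an integer $1\le r\le m$, and a power of two $p$ with $R^{-2}\ll p\ll m^2$. Consider the unit vectors $v$ for which some $J$ with $|J^c|\le2n_0$ has rank $r$, satisfies $p\le P_J^+(v,R)<2p$, and violates \eqref{dec}. Theorem \ref{ilo} partitions them into at most $2^n(m^{-2r}/p)^n$ parts of diameter at most $1/R$.

If a part with representative $v'$ contains a null vector, then $|(F+N)v'|_\infty\le L/R$. Apply Lemma \ref{ess} at scale $R/L$, with the set $J$ belonging to $v'$. Each row satisfies the last inequality with probability $O(m^rp)$. The total probability is thus at most
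$$2^n(m^{-2r}/p)^n\,O(m^rp)^{n'}\le O(1/m)^n\exp(O(\sqrt m)),$$
where the last factor accounts for the one or two missing rows. There are only $m^{O(1)}$ triples $(R,r,p)$.
\end{proof}

Let $\mathcal E$ be an event, of probability at least $1-\frac12\exp(-n^{\alpha/2})$, on which the conclusions of both lemmas hold. Since $\Sigma_J(R/L)\subset\Sigma_J^+(R)$, we have $P_J(R/L)\le L^2P^+_J(R)$. Comparing with \eqref{dec} gives the following.

\begin{corollary}[Bounded rank]\label{bdd}
On $\mathcal E$, for $v,J,R$ as in Lemma \ref{decay},
$$\rk_J(v,R)\le r_0:=\lfloor2\log L/\log m\rfloor=O_\alpha(\gamma).$$
\end{corollary}

\section{Structure of the periods}\label{sec-per}

Put $\eps_0:=L^{-K-1}$. We first show that the periods of a null vector are nearly collinear.

\begin{lemma}[No two independent periods]\label{two}
On $\mathcal E$, let $v$ be a null vector and let $|I^c|\le2n_0$. If $\theta,\theta'$ are $(I,\eps_0)$-periods of $v$ with $|\theta'|\le|\theta|\le R_*/L^2$, then
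$$|\Im(\bar\theta\theta')|\le|\theta|^2/n.$$
\end{lemma}

\begin{proof}
Suppose not, and choose the scale $R$ with $L|\theta|\le R<L^2|\theta|$. The lattice $\Gamma:=\Z\theta+\Z\theta'$ has covering radius at most $|\theta|\le R/L$. So $\Gamma\cap B(mR)$ contains $\gg L^2$ points at mutual distance at least $3mR/L$. By Cramer's rule, such a point $\theta''$ has coefficients of size at most $nmL^2$ in the basis $\theta,\theta'$. Hence $\|\theta''\|_I\le2n^{3/2}mL^2\eps_0\le T$. The translates of $\Sigma_I(R/L)$ by these points are therefore disjoint subsets of $\Sigma_I^+(R)$, and
$$P_I^+(R)\gg P_I(R/L).$$
By \eqref{dec}, this forces $\rk_I(v,R)=0$.

Let $I'$ be the core of $(v,I,R)$. Since $\theta,\theta'\in\Sigma_I^+(R)\subset Q_1$, we have $\nu(\theta)=\nu(\theta')=0$. Thus $|\Re(\theta v_\omega)|\le\eps_0$ and $|\Re(\theta'v_\omega)|\le\eps_0$ for $\omega\in I'$. Solving for $v_\omega$ gives $|v_\omega|\le2n\eps_0$. By \eqref{core}, all but $3n_0$ coordinates of $v$ are $O(n\eps_0)<L^{-K}$. This contradicts Lemma \ref{spread}.
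\end{proof}

\begin{lemma}[Linear decay]\label{linear}
On $\mathcal E$, let $v$ be a null vector and let $|J^c|\le n_0$. Let $R'\le R$ be scales with $L\le R\le R_*^{1/2}$, and put $r:=\rk_J(v,R)$. Then
$$P_J(R)\le8(5/\eps_0)^{r+2}\,\frac{R'}R\,P_J^+(R').$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{cluster} with $\eps=\eps_0$. The core $I$ satisfies $|I^c|\le2n_0$. Let $S$ be a subset of one cluster, of diameter $\Delta>0$, attained by $\theta_*,\theta^*\in S$. For $\theta\in S$, apply Lemma \ref{two} to $\theta^*-\theta_*$ and $\theta-\theta_*$. It shows that $\theta$ is within $\Delta/n$ of the line through $\theta_*$ and $\theta^*$. Its projection on that line lies between these two points, by the choice of $\Delta$. So $S$ is contained in a $\Delta\times2\Delta/n$ rectangle, and it splits into two sets of diameter at most $\frac\Delta2(1+4/n)$.

Start from a whole cluster, which has diameter at most $2mR$, and bisect $t:=\lceil\log_2(4R/R')\rceil$ times. Since $t\ll\sqrt m$, we have $(1+4/n)^t\le2$. We obtain at most $8R/R'$ pieces of diameter at most $mR'$. Translating a piece by one of its own points moves it into $\Sigma^+_J(R')$. Hence
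$$\#\Sigma_J(R)\le(5/\eps_0)^{r+2}\cdot\frac{8R}{R'}\cdot\#\Sigma_J^+(R'),$$
and we divide by $R^2$.
\end{proof}

By Corollary \ref{bdd}, the constant in Lemma \ref{linear} is at most
$$L_1:=8(5/\eps_0)^{r_0+2}\le n^{O_\alpha(\gamma^2)}.$$
Let $H$ be the least power of $L$ with $H\ge(L^6L_1)^3$. We now exclude periods entirely when the shift is far from real. The point is that a period pins down the real part of $\theta v$, and the equation $(F+N)v=0$ then pins down a good part of the imaginary part.

\begin{lemma}[No period at all]\label{one}
Suppose that $F$ and $y$ are as in Theorem \ref{null}(iii), and put $\eps_1:=y/(L^6H)$. On $\mathcal E$, outside a further event of probability at most $e^{-n}$, no null vector has a non-zero $(I,\eps_1)$-period $\theta$ with $|I^c|\le n_0$ and $|\theta|\le R_*^{1/4}$.
\end{lemma}

\begin{proof}
Fix $\theta$, and let $R$ be the scale with $|\theta|\le R<L|\theta|$. Fix a power of two $p$ with $R^{-2}\ll p\ll m^2$. There are $e^{o(n)}$ pairs $(\theta,p)$. Let $\mathcal V$ be the set of unit vectors $v$ for which there is $I=I(v)$ with $|I^c|\le n_0$, such that $\theta$ is an $(I,\eps_1)$-period and
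\begin{equation}\label{class}
p\le P_I^+(v,R)<2p,\qquad P_I(v,HR)\le2L_1p/H.
\end{equation}
By Lemma \ref{linear}, on $\mathcal E$ a null vector violating the lemma lies in one of these sets. So it suffices to show that $\mathcal V$ contains a null vector with probability at most $O(1/L)^n$. All of $1/p$, $H$, $|\theta|$ and $1/\eps_1$ are at most $\exp(O(\sqrt m))$.

Write $w:=\theta v$. Theorem \ref{ilo}, summed over the rank, partitions $\mathcal V$ into at most $(L/p)^n$ parts. On each of them, every coordinate of $w$ varies by at most $1$.

\emph{Planar noise.} There are two fixed sets of positive $\sigma$-measure such that $|\Im(\bar dd')|\gg1$ for all $d$ in the first and $d'$ in the second. By averaging, we can choose $d$ and $d'$ from them so that $(j,d),(j,d')\in I(v)$ for all but $O(n_0)$ indices $j$. Subdivide each part by specifying:
\begin{itemize}
\item $d$ and $d'$ to within $\eps_1/|\theta|$;
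\item the exceptional indices, and the corresponding $w_j$ to within $\eps_1$;
\item for the other $j$, the integers nearest to $\Re(dw_j)$ and $\Re(d'w_j)$.
\end{itemize}
The first two items have $e^{o(n)}$ possibilities and the third has $O(1)^n$. We obtain $O(L/p)^n$ parts, on each of which $w$ varies by $O(\eps_1)$ in $\ell^\infty$. If a part with representative $v'$ contains a null vector, then $|(F+N)v'|_\infty=O(L^2\eps_1/R)\le1/(HR)$. By Lemma \ref{ess} and \eqref{class}, the total probability is at most
$$O(L/p)^n\,O(L_1p/H)^{n'}\le O(1/L)^n.$$

\emph{Real noise.} Write $w=f+\ii g$ and $F=F_1+\ii F_2$, with $f,g,F_1,F_2$ real. The same subdivision, with a single real step $d$, gives $O(L/p)^n$ parts on each of which $f$ varies by $O(\eps_1)$ in $\ell^\infty$. Fix a part, and let $f^0$ be the value of $f$ at one of its vectors. For a large constant $C'$, the set
$$J:=\{(j,d)\in\Omega:\ \tor{df_j^0}\le C'\eps_1\}$$
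contains $I(v)$ for every $v$ in the part. Hence
\begin{equation}\label{PJ}
P_J(v,HR)\le2L_1p/H\qquad\text{throughout the part.}
\end{equation}

Put $h:=L^2\eps_1$. Let $N_i$ be the $i$th row of $N$, and let $\mathcal F_{J,i}$ be its $\sigma$-algebra from Lemma \ref{ess}. In the sum $N_i\cdot f^0$, each term $d_{ij}\eta_{ij}f_j^0$ with $(j,d_{ij})\in J$ is within $C'\eps_1$ of an integer. The remaining terms add up to an $\mathcal F_{J,i}$-measurable variable $\phi_i$. Thus
\begin{equation}\label{phi}
\tor{N_i\cdot f^0-\phi_i}\le h.
\end{equation}

Divide the part into cells, according to the point $t\in(h\Z)^{n'}$ obtained by rounding $F_2g-F_1f^0$. Since $g$ varies by at most $1$ in $\ell^\infty$, each $t_i$ ranges over a fixed interval of length at most $2L$. The real part of $(F+N)w=0$ reads $(F_1+N)f=F_2g$. So if the cell $t$ contains a null vector, then $|Nf^0-t|_\infty\le2h$. By \eqref{phi}, each of the events
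$$E_i(t_i):=\{\tor{\phi_i-t_i}\le3h\}\in\mathcal F_{J,i}$$
then occurs. For a given value of $\phi_i$, only $O(L)$ of the possible $t_i$ satisfy this inequality, and therefore
\begin{equation}\label{sumt}
\sum_{t_i}\P(E_i(t_i))\ll L.
\end{equation}

Let $U\subset\R^n$ be spanned by the right singular vectors of $F_2$ with singular value at least $y$, so that $\dim U\ge n/3$. Put $\delta:=1/(L^3H)$. On a cell, the projection of $g$ to $U$ has Euclidean diameter at most $2h\sqrt n/y\le\delta$. Its projection to $U^\perp$ lies in a ball of radius $\sqrt n$. We can therefore cut each cell into at most
$$(5\sqrt n/\delta)^{2n/3}\le(L^3H^{2/3})^n$$
pieces, on each of which $w$ varies by at most $3\delta$ in $\ell^\infty$. If a piece with representative $v'$ contains a null vector, then $|(F+N)v'|_\infty\le3L^2\delta/R\le1/(HR)$, and all the events $E_i(t_i)$ occur.

The rows are independent. By Lemma \ref{ess} and \eqref{PJ}, the probability that our part contains a null vector is at most
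$$(L^3H^{2/3})^n\prod_{i\le n'}\sum_{t_i}O\big(\P(E_i(t_i))L_1p/H+e^{-m}\big)\le(L^3H^{2/3})^n\,O(LL_1p/H)^{n'}.$$
Here we used \eqref{sumt}, and the fact that each sum has $O(L/h)$ terms while $e^{-m}/h\le p/H$. Summing over the $O(L/p)^n$ parts gives
$$O(L^5L_1H^{-1/3})^n\exp(O(\sqrt m))\le O(1/L)^n,$$
by the choice of $H$.
\end{proof}

\section{Proof of Theorems \ref{null}, \ref{lsv} and \ref{lsv2}}\label{sec-proofs}

\begin{proof}[Proof of Theorem \ref{null}]
Work on $\mathcal E$, let $v$ be a null vector, and take $J=\Omega$. Parts (i) and (iii) are trivial for $\beta>1/L$. For $\beta_0\le\beta\le1/L$, let $R\ge L$ be the power of $L$ with $R\le1/\beta<LR$. Then $R\le\exp(m^{1/4})$, and Lemma \ref{ess} gives $p_\beta(v)\ll P_\Omega(R)$.

For (i), Lemma \ref{linear} with $R'=1$ gives $P_\Omega(R)\ll m^2L_1/R\le m^2L_1L\beta$.

For (iii), we also discard the exceptional event of Lemma \ref{one}. Apply Lemma \ref{cluster} with $\eps=\eps_1$. Differences within a cluster are periods of modulus at most $2mR\le R_*^{1/4}$, so each cluster is a single point. By Corollary \ref{bdd},
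$$P_\Omega(R)\le(5/\eps_1)^{r_0+2}R^{-2}\le(n/y)^{O_{\alpha,\gamma}(1)}\beta^2.$$

For (ii), let $u:=\lceil\sqrt A\rceil$, and let $R_0$ be the least scale exceeding $8(5/\eps_0)^{u+2}n^{A+1}$. Consider the scales $R=R_0L^t$ with $1\le t\le2t_0u$. All of them are at most $n^{A+O_\alpha(\gamma\sqrt A)}$. If the rank is at most $u$ at one of them, then Lemma \ref{linear} gives $P_\Omega(R)\ll m^2n^{-A-1}$ there. Otherwise \eqref{dec} applies at each step, and at the last scale
$$P_\Omega(R)\le m^{-2t_0u^2}P_\Omega(R_0)\ll m^2n^{-2A}.$$
In both cases $p_{1/R}(v)\le n^{-A}$ for one of these scales, and $p_\beta$ is monotone in $\beta$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{lsv} and \ref{lsv2}]
Let $G=M+N$ have rows $G_1,\dots,G_n$, and let $\ell\in\{1,2\}$. Suppose that $s_{n+1-\ell}(G)\le\eps$. Then there is an $\ell$-dimensional space of row vectors $x$ with $|xG|\le\eps|x|$. Choose a set $S$ of $\ell$ coordinates on which a basis of this space has a minor of maximal modulus. By Cramer's rule, the space contains vectors $x^{(i)}$, $i\in S$, with $|x^{(i)}|_\infty\le1$, whose restrictions to $S$ are the standard basis vectors. If $v$ is any unit vector annihilated by the rows $G_j$ with $j\notin S$, then
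$$|G_i\cdot v|=|x^{(i)}Gv|\le\sqrt n\,\eps\qquad\text{for each }i\in S.$$

Fix $S$, condition on the rows outside $S$, and fix such a $v$. The rows in $S$ are independent, so these inequalities hold with conditional probability at most $p_{\sqrt n\eps}(v)^\ell$. Let $F$ be $M$ with the rows in $S$ removed. If Theorem \ref{null} gives the bound $p_{\sqrt n\eps}(v)\le q$, we conclude that
$$\P(s_{n+1-\ell}(G)\le\eps)\le n^\ell\big(q^\ell+\exp(-n^{\alpha/2})\big).$$
Under the hypothesis of Theorem \ref{lsv2}(ii), interlacing shows that $\Im F$ has at least $n/2-2\ge n/3$ singular values that are at least $y$.

Parts (i) and (iii) of Theorem \ref{null} now give Theorems \ref{lsv}(i) and \ref{lsv2} for $\eps\ge\beta_0$, after enlarging the constants. For smaller $\eps$, use the estimate at $\eps=\beta_0$, which is less than $\exp(-n^{c_0})$. Part (ii), with $A+2$ in place of $A$, gives Theorem \ref{lsv}(ii).
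\end{proof}

\section{Proof of the shattering theorems}\label{sec-final}

For a simple eigenvalue $\lambda$ of $G$, with unit right and left eigenvectors $v$ and $u$, put $\kappa(\lambda):=1/|u^*v|$. If all eigenvalues are simple, then
\begin{equation}\label{kappa}
\kappa_V(G)\le\sum_\lambda\kappa(\lambda).
\end{equation}
To see this, scale the column of $V$ belonging to $\lambda$ to have norm $\kappa(\lambda)^{1/2}$, and bound $\|V\|$ and $\|V^{-1}\|$ by their Hilbert--Schmidt norms.

For $0<\delta\le1$, call a point $z$ \emph{$\delta$-safe} if
$$s_{n-1}(G-z)>2\delta^{2/3}\qquad\text{and}\qquad s_n(G-z)>2\delta^{4/3}.$$

\begin{lemma}[Safe points]\label{safe}
Let $\lambda$ be an eigenvalue of $G$ within distance $\delta$ of a $\delta$-safe point $z$. Then $\lambda$ is simple, $\kappa(\lambda)\le\delta^{-1/3}$, and all other eigenvalues are at distance at least $\delta$ from $\lambda$.
\end{lemma}

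\begin{proof}
We have $s_{n-1}(G-\lambda)>\delta^{2/3}$, so the kernel and cokernel of $G-\lambda$ are spanned by unit vectors $v$ and $u$. Put $b:=u^*v$. The vector $v-bu$ is orthogonal to $u$, so it equals $(G-\lambda)v'$ for some $v'\perp v$ with $|v'|\le\delta^{-2/3}$. With $\zeta:=z-\lambda$,
$$(G-z)(v+\zeta v')=-\zeta bu-\zeta^2v'.$$
Since $|v+\zeta v'|\ge1$, we get $2\delta^{4/3}<\delta|b|+\delta^{4/3}$, that is, $|b|>\delta^{1/3}$. In particular $v$ is not in the range of $G-\lambda$, so $\lambda$ is simple.

If $w$ is a unit eigenvector for another eigenvalue $\lambda'$, then $u^*w=0$. Hence
$$\delta^{1/3}<|b|\le\dist(v,\C w)=\dist(w,\C v)\le\delta^{-2/3}|(G-\lambda)w|=\delta^{-2/3}|\lambda'-\lambda|.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The eigenvalues of $G=M+N$ lie in $D:=B(3n^{\gamma+1})$. We apply Theorems \ref{lsv} and \ref{lsv2} to $M-z$ for $|z|\le4n^{\gamma+1}$, with $\gamma+2$ in place of $\gamma$. Call $z$ \emph{$y$-degenerate} if fewer than $n/2$ singular values of $\Im M-(\Im z)I$ are at least $y$. For some $C_1=C_1(\alpha,\gamma)\ge1$, we obtain
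\begin{equation}\label{u1}
\P(z\text{ is not }\delta\text{-safe})\le n^{C_1}\delta^{4/3}+2\exp(-n^{c_0})
\end{equation}
for all such $z$. If $z$ is not $y$-degenerate and $\exp(-n^{c_0})\le y\le1$, then also
\begin{equation}\label{u2}
\P(z\text{ is not }\delta\text{-safe})\le(n/y)^{C_1}\delta^{8/3}+2\exp(-n^{c_0}).
\end{equation}

If $z$ is $y$-degenerate, then $\Im M-(\Im z)I$ has norm at most $y$ on a subspace of dimension greater than $n/2$. Two such subspaces have a non-zero vector in common. So the imaginary parts of any two $y$-degenerate points differ by at most $2y$, and all these points lie within $2y$ of one horizontal line $\mathcal L$.

Suppose first that $\exp(-n^{c_0/2})\le\eps\le n^{-2}$. Put $\delta:=\eps^{1/(3C_1)}$ and $y:=\delta/5$. The points of $D$ within $\delta/2$ of $\mathcal L$ are covered by $O(n^{\gamma+1}/\delta)$ disks of radius $\delta$ centered in $D$. The rest of $D$ contains no $y$-degenerate point, and it has an $\eps$-net of size $O(n^{2\gamma+2}/\eps^2)$ consisting of its own points. By \eqref{u1} and \eqref{u2}, all centers of the first kind are $\delta$-safe and all points of the second net are $\eps$-safe, except with probability at most
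$$n^{C_2}\big(\delta^{1/3}+\delta^{-C_1}\eps^{2/3}\big)+\exp(-n^{c_0}/2)\le2n^{C_2}\eps^{1/(9C_1)}+\exp(-n^{c_0}/2),$$
where $C_2=C_2(\alpha,\gamma)$. In that case Lemma \ref{safe} applies to every eigenvalue. As $\delta\ge\eps$, it gives $\gap(G)\ge\eps$, and by \eqref{kappa} also $\kappa_V(G)\le n\eps^{-1/3}\le1/\eps$.

For $\eps>n^{-2}$ the theorem is trivial once $C\ge2c$. For $\eps<\exp(-n^{c_0/2})$, use the bound just proved at $\eps=\exp(-n^{c_0/2})$, and decrease $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\xi$ is supported on a line, we subtract a constant and rotate to make it real. This rotates $M$ after adding to it a matrix of norm $O_\xi(n)$. So we may assume that $\xi$ is either real or not supported on a line. Increase $\gamma$ so that $\gamma\ge1$ and $\P(|\xi|>n^\gamma)\le n^{-A-3}$. At the cost of $n^{-A-1}$ in probability, we condition on all entries having modulus at most $n^\gamma$. They remain iid.

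Let $\xi,\xi'$ be two independent copies of an entry. For a large constant $K'$, consider the event
$$E:=\{|\xi|\le K',\ |\xi'|\le K',\ |\xi-\xi'|\ge1/K'\}.$$
Its probability is bounded below, and the law $\sigma$ of $\xi-\xi'$ given $E$ does not depend on $n$. If $\xi$ is not supported on a line, then for large $K'$ the law $\sigma$ is not supported on a line through the origin. Thin $E$, using independent randomness, to an event $E'$ of probability $n^{-1/2}$. Put $(a,d):=(\xi',\xi-\xi')$ on $E'$, and $(a,d):=(\xi,0)$ otherwise.

The pair $(\xi,\xi')$ is exchangeable given $E'$. So if $\eta$ is an independent uniform element of $\{0,1\}$, then $a+d\eta$ has the law of $\xi$. Hence the conditioned matrix has the law of a $(1/2,\gamma)$-noise. Theorem \ref{main2}, with $\eps=n^{-B}$ and $B$ large, gives \eqref{shatter}.
\end{proof}

\end{document}
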